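\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathsf M}\newcommand{\NN}{\mathsf N}\newcommand{\LL}{\mathsf L}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}\newcommand{\wt}{\widetilde}\newcommand{\uhom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
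\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Skeletons over the complement of the discriminant]{Skeletons over the Complement of the Discriminant and the Toric Monodromy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $\C^*$ acting on $\C^N$, Zhou joined the skeletons mirror to the two GIT quotients by a family of skeletons and found where its sheaf category jumps. We prove this for every wall between two chambers of every faithful torus action. We then construct a single family over the whole space of Laurent polynomials that are nondegenerate at infinity. Its sheaf categories form a local system, whose parallel transport recovers line bundle twists and window equivalences. For Calabi--Yau actions this proves the toric monodromy conjecture, with no quasi-symmetry hypothesis.
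\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Families of Skeletons}
The coherent-constructible correspondence encodes a toric stack in a conic subset of the cotangent bundle of a torus, its skeleton. A fan is a discrete object, but a skeleton can move. Zhou \cite{Z1} used this to realize the flips and flops of a $\C^*$-action as one-parameter families of skeletons.

A torus of higher rank has many walls, and the equivalences attached to them satisfy relations. Mirror symmetry predicts that they extend to an action of the fundamental group of a discriminant complement. This group is hard to compute. We avoid computing it, by placing a skeleton over every point of the discriminant complement and proving that the sheaf category is locally constant.

\subsection{Setup and Results}
Let $G\subset(\C^*)^N$ be a subtorus of rank $k$, with $0<k<N$, and put $n=N-k$. Its character lattice $\LL$ sits in an exact sequence
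\[0\to\MM\to\Z^N\xrightarrow{\mu}\LL\to0 .\]
The weights are $\beta_i=\mu(e_i)$, and $v_i\in\NN=\MM^\vee$ is the restriction of the $i$-th coordinate. For a relatively open cone $C$ of the secondary fan, whose support is $\cone(\beta_1,\dots,\beta_N)$, put
\[\Sigma_C=\{I\subset[N]: C\subset\cone(\beta_j:j\notin I)\},\qquad
\cX_C=[\{x\in\C^N:\{i:x_i=0\}\in\Sigma_C\}/G].\]
If $C$ is a chamber, $\cX_C$ is a smooth toric Deligne--Mumford stack.

Let $\cY=\R^N/\MM$. It fibers over $\LL_\R$ with $n$-dimensional tori $\cY_t$ as fibers. For $d\in\Z^N$ and $I\subset[N]$ define the {\bf piece}
\[\La(d,I)=\Big\{\big(y,-\textstyle\sum_{i\in I}\xi_i\,dy_i\big): y\in d+[0,1]^N,\ \ y_i=d_i\text{ and }\xi_i\ge0\text{ for }i\in I\Big\}.\]
Let $\La_C$ be the union of the pieces with $I\in\Sigma_C$, viewed in $T^*\cY$ or $T^*\T^N$. Then $Sh(\cY,\La_C)\simeq\QCoh(\cX_C)$. For a chamber $C$ and $t\in\LL$, the restriction of $\La_C$ to $\cY_t$ is the skeleton of Fang--Liu--Treumann--Zaslow.

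Let $\omega$ be a relatively open wall between chambers $C_+$ and $C_-$. Let $\lambda\in\LL^\vee$ be its primitive normal, positive on $C_+$. Put
\[a_i=\lambda(\beta_i),\qquad [N]_\pm=\{i:\pm a_i>0\},\qquad \eta_\pm=\sum_{i\in[N]_\pm}|a_i| ,\]
and label the chambers so that $\eta=\eta_+-\eta_-\ge0$. Let $\cZ$ be the GIT quotient stack of the fixed locus $(\C^N)^\lambda$ by $G/\lambda$ for the stability condition $\omega$. We call $\lambda(\chi)$ the weight of $\chi\in\LL$, and write $\cP_\chi=\cO(-\chi)$. A {\bf window} is a finite interval $W\subset\Z$.

\begin{theorem}[\cite{Se,HL,BFK}]\label{t:B}
If $|W|=\eta_\pm$, the subcategory of $\QCoh(\cX_\omega)$ generated by the $\cP_\chi$ with $\lambda(\chi)\in W$ is mapped equivalently onto $\QCoh(\cX_{C_\pm})$ by restriction.
\end{theorem}

For $\eta=0$ this defines the {\bf window equivalence} $\Phi_W:\QCoh(\cX_{C_+})\to\QCoh(\cX_{C_-})$.

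Define the {\bf window skeleton} $\La_W\subset T^*\cY$ as the union of the pieces $\La(d,I)$ with $I\in\Sigma_\omega$ such that
\[a\cdot d\le\max W\ \text{ if }I\supset[N]_+,\qquad a\cdot d\ge\min W\ \text{ if }I\supset[N]_- .\]

\begin{theorem}\label{t:wall}
Fix $\alpha\in\Z$. For $0\le j\le\eta$ let $W_j=\{\alpha,\dots,\alpha+\eta_-+j-1\}$ and $\cA_j=Sh(\cY,\La_{W_j})$. Let $W=W_\eta$.
\begin{enumerate}
\item $\La_W=\La_{C_-}$ over $\{\lambda<\min W\}$, and $\La_W=\La_{C_+}$ over $\{\lambda>\max W\}$.
\item For $t\in\LL_\R$, let $j(t)$ be the number of elements of $\{\alpha,\dots,\alpha+\eta-1\}$ smaller than $\lambda(t)$. Restriction is an equivalence
$\cA_{j(t)}\simeq Sh(\cY_t,\La_W|_{\cY_t})$.
\item For $1\le j\le\eta$ there is a semi-orthogonal decomposition $\cA_j=\langle\QCoh(\cZ),\cA_{j-1}\rangle$, which restricts to compact objects.
\end{enumerate}
\end{theorem}

When $k=1$ and no weight is zero, $\cZ$ is a point and this is the main theorem of \cite{Z1}, where our $W$ is written $-W$.

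We now pass from one wall to the whole parameter space. For $c\in\C^N$ let $f_c(z)=\sum c_iz^{v_i}$, a function on $\MM_{\C^*}$. A {\bf face at infinity} is a non-empty face $\Theta$ of $\operatorname{conv}(0,v_1,\dots,v_N)$ not containing $0$. Call $c$ {\bf nondegenerate} if $\sum_{v_i\in\Theta}c_iz^{v_i}$ has no critical point for any such $\Theta$. These $c$ form a Zariski open set $\widehat B\subset\C^N$, on which $\MM_{\C^*}=\MM_\R\times\MM_\T$ acts by rescaling $z$. Each non-zero vertex carries a non-zero coefficient, so $\MM_\R$ acts freely and properly. We obtain a principal $\MM_\T$-bundle from a manifold to an orbifold,
\[\pi:E=\widehat B/\MM_\R\longrightarrow B=[\widehat B/\MM_{\C^*}].\]

Let $B^\circ\subset B$ be the locus where no $c_i$ vanishes. There we write
\[c_i=\exp(-\tilde s_i+2\pi\sqrt{-1}\,y_i),\qquad s=\mu(\tilde s),\qquad t=\mu(y).\]
Thus $B^\circ\subset\LL_\R\times\LL_\T$ and $\pi^{-1}B^\circ\subset\LL_\R\times\T^N$. Let $\wt B$ be the preimage of $B^\circ$ in $\LL_\R\times\LL_\R$.

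Call a chamber {\bf nef} if its closure contains the anticanonical character $\sum\beta_i$. Nef chambers always exist. The action is {\bf Calabi--Yau} if $\sum\beta_i=0$, and then every chamber is nef.

\begin{theorem}[Main Theorem]\label{t:main}
There is a closed conic set $\La\subset T^*E$, non-characteristic for the fibers of $\pi$, with the following properties.
\begin{enumerate}
\item The sheaf of categories $\cC(U)=Sh(\pi^{-1}U,\La)$ is locally constant on $B$. Its stalk at $b$ is $Sh(E_b,\La|_{E_b})$.
\item For each nef chamber $C$ there is $s_C\in C$ such that $B_C=(s_C+C)\times\LL_\T$ lies in $B$, and over $B_C$ the set $\La$ is the pull-back of $\La_C\subset T^*\T^N$. Hence the sections of $\cC$ over $\wt B_C=(s_C+C)\times\LL_\R$ form $\QCoh(\cX_C)$, and the deck transformation $\chi\in\LL$ acts by $\otimes\,\cP_\chi$.
\item Let $\omega$ be a wall between nef chambers $C_\pm$, so that $\eta=0$. Choose $s_\pm\in s_{C_\pm}+C_\pm$, $s_\omega\in\omega$, and $t\in\LL_\R$ with $h=\lambda(t)\notin\frac12\eta_++\Z$. For $R\gg0$, the segment from $(s_++Rs_\omega,t)$ to $(s_-+Rs_\omega,t)$ lies in $\wt B$. Parallel transport along it is $\Phi_W$, for
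\[W=\{j\in\Z:|j-h|<\eta_+/2\}.\]
\end{enumerate}
\end{theorem}

Every window of size $\eta_+$ occurs in (3). For a Calabi--Yau action, $\widehat B$ is the complement of the zero set of the principal $A$-determinant $E_A(f_c)$; see \cite[Ch.~10]{GKZ} and \cite[\S3.1]{SV}. Passing to compact objects gives the toric monodromy conjecture \cite[Conjecture 1.2]{BHH}, together with the compatibilities predicted in \cite[\S1.2]{KiS}.

\begin{corollary}\label{c:conj}
For every Calabi--Yau subtorus $G$, the fundamental groupoid of $[(\C^N\setminus\{E_A=0\})/\MM_{\C^*}]$ acts on the categories $\Coh(\cX_C)$. The action extends the line bundle twists and all the window equivalences.
\end{corollary}

There is also a consequence for compact Calabi--Yau varieties, of the kind predicted by Kontsevich and Horja \cite{Ho}. Let $\cX'$ be a projective quotient of $\C^{N-l}$ by a faithful action of $G$, with chamber $C$. Let $\chi_1,\dots,\chi_l\in\LL\cap\overline C$ add up to its anticanonical character. Adding $l$ coordinates of weights $-\chi_j$ gives a Calabi--Yau action on $\C^N$, with $\cX_C=\operatorname{Tot}_{\cX'}\bigoplus\cO(-\chi_j)$.

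\begin{corollary}\label{c:ci}
Let $Y\subset\cX'$ be the zero locus of a regular section of $\bigoplus\cO(\chi_j)$. Then $\pi_1(B^\circ)$ acts on $\Coh(Y)$, and the loops in $B_C$ act by line bundles.
\end{corollary}

The set $\La$ depends on auxiliary choices. Outside the regions $B_C$ it is defined as the attractor of a flow, and we do not prove that it is subanalytic or Lagrangian there. We also do not extend $\cC$ across the discriminant.

\subsection{Related works}

\subsubsection{Windows and monodromy}
The conjecture comes from brane transport in gauged linear sigma models \cite{HHP}. It was verified in examples by Donovan--Segal \cite{DS} and Kite \cite{Ki}. Halpern-Leistner--Sam \cite{HLS} proved it for quasi-symmetric actions, those for which the weights on each line through the origin add up to zero. Huang--Zhou \cite{HZ} extended the skeletons of \cite{Z1} to that case; see also \cite{DK}.

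\v Spenko--Van den Bergh \cite{SV} constructed an action on the derived category of the toric boundary divisor. Barbieri--Hanlon--Hicks \cite{BHH} treated Calabi--Yau surfaces by moving stops, and record the general conjecture as open. Line bundle monodromy as in Theorem \ref{t:main}(2) appears in \cite{Ha,Z2}.

\subsubsection{Invariance of sheaf categories}
Invariance under Weinstein or Liouville deformations, with isotropy hypotheses on the skeletons, is due to Zhou \cite{Z2}, Nadler--Shende \cite{NS} and Li \cite{Li}. Theorem \ref{t:inv} below is a version for arbitrary cores and an arbitrary base. Its first step uses positive push-offs as in \cite{Z1,Z2}. Its second step takes a limit of sheaves in the manner of \cite{AI,GV}; the principle that a conformally contracting map should have a fixed object is that of \cite{AHV}.

That the FLTZ skeleton arises from a tropical limit of $f_c$ is known from \cite{GaS,Z3}. We give a direct proof for the flow used here.

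\subsection{Sketch of the Proof}
Suppose two homogeneous Hamiltonians $p,q$ are such that the flow of $q$ increases $p$ on $\{p\ge0\}$. Then the flow stretches the covectors in this region exponentially and draws them to a core. A sheaf with singular support in a nearby core converges under the flow to a sheaf with singular support in this one. This proves local constancy.

We take $p$ and $q$ to be, roughly, $\operatorname{Re}f_c$ and $\operatorname{Im}f_c$, written in the moment coordinates $u=\sum|c_iz^{v_i}|v_i$. Their Poisson bracket is the squared length of $df_c$, so the hypothesis on $(p,q)$ comes from nondegeneracy. Deep in a chamber the flow has almost conserved quantities, which force the core to be $\La_C$.

Where all monomials have negative real part, the core has no non-zero covector. Stalks there are therefore preserved when the $|c_i|$ vary. These stalks are corepresented by the line bundles of a window, which identifies the transport. Theorem \ref{t:wall} is proved separately, by a microlocal cut-off that reduces it to a single linear relation.

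\subsection{Notation}
We write $[N]=\{1,\dots,N\}$, $e_J=\sum_{j\in J}e_j$, $\T=\R/\Z$, $\MM_\R=\MM\otimes\R$ and so on. We put $\sigma=\cone(v_1,\dots,v_N)$ and $V\xi=\sum\xi_iv_i$. On $\R^N$ we use the $\ell^1$ norm. On $\NN_\R$ we use a Euclidean norm with $|v_i|\le1$. Homogeneous means positively homogeneous of degree one. A covector along an $\MM_\R$-orbit is written $-u$ with $u\in\NN_\R$.

All categories are $\C$-linear and derived. $Sh(X,\La)$ is the dg category of unbounded complexes of sheaves with singular support in $\La$, and $\Coh$ is the bounded coherent category. For a submanifold $X'\subset X$, $\La|_{X'}$ is the image in $T^*X'$ of the part of $\La$ over $X'$.

\section{Examples}

\begin{example}
Take weights $(1,-1)$. Then $f_c=(c_1+c_2)z$ and $B=\PP^1\setminus\{-1\}$. Before any smoothing, the core in the circle $E_b$ is the zero section together with one ray, placed where $c_1+c_2>0$. As $|c_2/c_1|$ grows from $0$ to $\infty$, the ray travels from $\{y_1=0\}$ to $\{y_2=0\}$. Passing on the two sides of $c_2/c_1=-1$ sends it along the two arcs of the circle. These motions give two consecutive windows.
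\end{example}

\begin{example}
The weights $(1,0),(1,0),(0,1),(0,1),(-2,-2)$ are Calabi--Yau but not quasi-symmetric. One of the three quotients is the canonical bundle of $\PP^1\times\PP^1$. In the coordinates $x=c_1c_2/c_5^2$ and $x'=c_3c_4/c_5^2$,
\[B^\circ=(\C^*)^2\setminus\{(1-4x-4x')^2=64xx'\}.\]
Corollary \ref{c:ci} makes its fundamental group act on the derived category of any curve of bidegree $(2,2)$.
\end{example}

\begin{example}
The vectors $v_i=(1,0),(0,1),(-1,2),(0,-1)$ are not Calabi--Yau. Here $\widehat B=\{c_1c_3c_4(c_2^2-4c_1c_3)\ne0\}$. The nef chambers give the Hirzebruch surface $\mathbb F_2$ and the stack $\PP(1,1,2)$, and $a=(1,-2,1,0)$. Theorem \ref{t:main}(3) excludes $h\in\Z$, that is $c_1c_3/c_2^2>0$. This is the ray through the degenerate value $1/4$.
\end{example}

\section{Background}

\subsection{Microlocal Sheaves}
We use the following results. They hold for unbounded complexes, since the non-characteristic deformation lemma does \cite{RS}.

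\smallskip
(S1) We use the singular support estimates for proper direct images, non-characteristic inverse images and $\uhom$, and the microlocal Morse lemma \cite[\S5.4]{KS}. For a closed embedding $i$ that is non-characteristic for $F$, the map $i^*F\otimes i^!\C\to i^!F$ is an isomorphism. For a sequence of sheaves, $SS(\colim F_j)\subset\bigcap_m\overline{\bigcup_{j\ge m}SS(F_j)}$; see \cite[Exercise V.7]{KS} and \cite{GV}.

\smallskip
(S2) Let $Y$ be a closed manifold. Consider a smooth family of homogeneous symplectomorphisms of $T^*Y\setminus0$, parametrized by a contractible manifold $P$ and equal to the identity at a base point. It is quantized by a kernel on $Y\times Y\times P$ \cite[Theorem 3.7, Remark 3.9]{GKS}. The kernel extends a sheaf $F$ on $Y$ to a sheaf on $Y\times P$, whose singular support outside the zero section is the movie of $SS(F)$. For the flow $\psi^r$ of a Hamiltonian $g$, the movie consists of the covectors $\psi^r(x)-g(x)\,dr$ with $x\in SS(F)\setminus0$.

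\smallskip
(S3) Let $F$ be a sheaf on $X\times\R$ whose singular support has $dr$-component $\le0$. Then $\Gamma(O\times(r,r'),F)$ does not depend on $r'$, for $O\subset X$ open \cite[Propositions 3.5.3, 5.2.3]{KS}. Hence the slices $F_r$ form a direct system, compatibly with restriction in $X$, and $F_r=\colim_{r'\uparrow r}F_{r'}$.

\smallskip
(S4) For a closed convex polyhedral cone $\tau\subset\NN_\R$, let $\mathbf e_\tau$ be the Fourier--Sato transform of $\C_\tau$. We normalize it so that $\mathbf e_\tau=\C_{\operatorname{Int}\tau^\vee}[n]$ for strongly convex $\tau$ \cite[Lemma 3.7.10]{KS}. Let $\MM_\R$ act freely by translations on an affine space. The proper-support convolution $F\mapsto F*\mathbf e_\tau$ is left adjoint to the inclusion of the sheaves with singular support in $\{u\in\tau\}$. Moreover, every point of $SS(F*\mathbf e_\tau)$ is a limit of points $(y_j+m_j,\xi_j)$, where
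\[(y_j,\xi_j)\in SS(F),\qquad (m_j,\xi_j')\in SS(\mathbf e_\tau),\qquad \xi_j|_{\MM_\R}-\xi_j'\to0 .\]
These are Tamarkin's projector and his estimate for non-proper linear direct images; see \cite{GS}.

\subsection{Coherent-Constructible Correspondence}\label{s:ccc}
We need the correspondence \cite{FLTZ,Ku} only for $\C^N$, in the form used in \cite{Z1,HZ}. Let $S=\C[x_1,\dots,x_N]$, graded by $\LL$. A sheaf $F$ on $\cY$ with singular support in the union of all pieces is constant on each cube $d+(0,1]^N$. Denote its stalk there by $F_{\mu(d)}$. The generization maps make $\bigoplus F_\chi$ a graded $S$-module. This is an equivalence with $\QCoh([\C^N/G])$, under which $F_\chi=\Hom(\cP_\chi,F)$.

Let $\Kos_I(F)$ be the Koszul complex of $F$ in the variables $x_i$, $i\in I$. Its part of degree $\mu(d)$ is the total complex of the cube $(F_{\mu(d-e_J)})_{J\subset I}$. Up to shift, this is the microstalk of $F$ along $\La(d,I)$, and $SS(F)$ is the union of the pieces with non-zero microstalk.

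A module is a direct image from $\cX_C$ if and only if $\Kos_I$ kills it for all $I\notin\Sigma_C$. This gives $Sh(\cY,\La_C)\simeq\QCoh(\cX_C)$. In the same way, local systems correspond to direct images from the open torus.

\subsection{Chambers and Walls}
We recall some toric GIT \cite[Ch.~14, 15]{CLS}. For a chamber $C$, the vectors $(v_i)_{i\in I}$ are independent for $I\in\Sigma_C$, and their cones form a fan with support $\sigma$. So for $u\in\sigma$ there is a unique $\xi^C(u)\in\R^N_{\ge0}$ with $V\xi^C(u)=u$ and $\supp\xi^C(u)\in\Sigma_C$. Different chambers give different maps $\xi^C$.

For a wall $\omega$ and $s_\omega\in\omega$, let $\overline\Sigma$ be the normal fan of the polyhedron $\mu^{-1}(s_\omega)\cap\R^N_{\ge0}$. Its cones are strongly convex and its support is $\sigma$. For $\tau\in\overline\Sigma$, let $I_\tau$ index the coordinates that vanish on the corresponding face.
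\begin{itemize}
\item[(W1)] We have $\tau=\cone(v_i:i\in I_\tau)$, and $\Sigma_\omega$ consists of the subsets of the $I_\tau$. If $\xi\ge0$, $\supp\xi\in\Sigma_\omega$ and $V\xi\in\tau$, then $\supp\xi\subset I_\tau$.
\item[(W2)] A linear relation among the $v_i$ with support in $\Sigma_\omega$ is a multiple of $a$. Each $I_\tau$ contains both of the non-empty sets $[N]_\pm$, or neither.
\item[(W3)] $\Sigma_{C_\pm}=\{I\in\Sigma_\omega:I\not\supset[N]_\pm\}$.
\end{itemize}

\section{Variation of Cores}

In this section $\pi:E\to B$ is any smooth bundle whose fiber $Y$ is a closed manifold. Let $p,q$ be smooth homogeneous functions on the relative cotangent bundle minus its zero section. Let $\phi_b^r$ be the Hamiltonian flow of $q$ on $T^*E_b\setminus0$. A dot denotes the derivative along this flow.

\begin{definition}
The pair $(p,q)$ is {\bf expanding} if $\dot p>0$ on $\{p\ge0\}$. Pull $p$ and $q$ back to the covectors of $E$ that are non-zero on the fiber. The {\bf core} $\La\subset T^*E$ consists of the zero section and those covectors whose backward trajectory under $q$ stays in $\{p\ge0\}$ and has length tending to $0$. We write $\La_b=\La|_{E_b}$.
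\end{definition}

Fix an expanding pair. We work over a relatively compact ball $U$ in a trivializing chart, and write covectors on $Y\times U$ as $(x;b,\nu)$ with $x\in T^*Y$.

\begin{lemma}\label{l:core}
There are $A,\kappa>0$ such that
\begin{equation}\label{e:exp}
|\phi^r_b(x)|\ge A^{-1}e^{\kappa r}|x|\qquad\text{whenever }p_b(x)\ge0,\ r\ge0 .
\end{equation}
The core is closed and non-characteristic for the fibers. A non-zero $x$ lies in $\La_b$ if and only if its backward trajectory stays in $\{p_b\ge0\}$. On $\La_b\setminus0$ we have $q=0$ and $p>0$.
\end{lemma}

\begin{proof}
The set $\{p\ge0\}$ is forward invariant. By compactness there is $A_0$ such that on this set
\[\dot p\ge|x|/A_0,\qquad p\le A_0|x|,\qquad \big|\tfrac{d}{dr}|x|\big|\le A_0|x| .\]
The function $p+|x|/(2A_0^2)$ is comparable to $|x|$ and has derivative at least $|x|/(2A_0)$. This gives \eqref{e:exp}, with constants depending only on $A_0$.

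So a backward trajectory in $\{p_b\ge0\}$ decays exponentially. As $\dot\nu=-\partial_bq$, it has exactly one lift to the core, namely
\begin{equation}\label{e:nu}
\nu=-\int_{-\infty}^0(\partial_bq)(\phi_b^r(x))\,dr .
\end{equation}
This expression is continuous in $(x,b)$ and is $O(|x|)$. Hence $\La$ is closed and non-characteristic. Finally, $q$ is conserved, $p$ is strictly increasing, and both tend to $0$ as $r\to-\infty$.
\end{proof}

\begin{theorem}\label{t:inv}
The sheaf of categories $U\mapsto Sh(\pi^{-1}U,\La)$ is locally constant. If $U$ is contractible and $b\in U$, restriction to $Sh(E_b,\La_b)$ is an equivalence. The same holds for the preimage of $\La$ in a regular covering space of $E$.
\end{theorem}

\begin{proof}
Fix $b_0\in B$. Choose a smooth homogeneous function $g>0$ on $T^*Y\setminus0$ that equals $p_{b_0}$ near $\La_{b_0}\setminus0$. Let $\psi^r$ be its flow. Near $\La_{b_0}\setminus0$, the derivative of $q_{b_0}$ along $\psi^r$ is $-\dot p<0$. Since $\La$ is closed and $q$ vanishes on it, there are $r_0>0$ and a neighborhood $U_0$ of $b_0$ such that
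\begin{equation}\label{e:good}
\psi^r(\La_b\setminus0)\cap\La_b=\emptyset,\qquad p_{b'}>0\ \text{ on }\La_b\setminus0
\end{equation}
for all $b,b'\in U_0$ and $0<r<r_0$.

We show that restriction from any ball $U\subset U_0$ to any $b_1\in U$ is an equivalence. Inclusions of such balls then induce equivalences, and the first two assertions follow.

\smallskip
{\bf Step 1: Fully-faithfulness.}
Let $F,F'\in Sh(Y\times U,\La)$. Apply the kernel of $\psi$ to $F'$ to get $\wt F'$ on $Y\times U\times\R$. Let $\cH$ be the direct image of $\uhom(F\boxtimes\C_\R,\wt F')$ on $U\times\R$.

Over $U\times(0,r_0)$, suppose that a covector in $SS(F\boxtimes\C_\R)$ and a covector in $SS(\wt F')$ have the same $Y$-component. This component is zero by \eqref{e:good}, so both covectors are zero by Lemma \ref{l:core}. By (S1), $\cH$ is locally constant on $U\times(0,r_0)$.

For $U'\subset U$ open and $J$ an open interval, write $\cH(J)=\Gamma(U'\times J,\cH)$. There is a fiber sequence
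\[\Gamma_{U'\times0}(\cH)\to\cH((-r_0,r_0))\to\cH((-r_0,0))\oplus\cH((0,r_0)).\]
The slice $r=0$ is non-characteristic for $\wt F'$, so the first term is $\Hom_{Y\times U'}(F,F')[-1]$. By adjunction and (S3) applied to $\wt F'$, the middle term maps isomorphically to $\cH((-r_0,0))$. Therefore
\[\Hom_{Y\times U'}(F,F')\simeq\cH((0,r_0)),\]
naturally in $U'$. So $\pi_*\uhom(F,F')$ is locally constant.

Let $i$ denote the inclusion of $b_1$, or of its fiber. We have $i^!\pi_*\uhom(F,F')=\Hom(i^*F,i^!F')$, and $i$ is non-characteristic for both $\pi_*\uhom(F,F')$ and $F'$. By (S1), restriction identifies the stalk at $b_1$, and hence $\Hom(F,F')$, with $\Hom(i^*F,i^*F')$.

\smallskip
{\bf Step 2: Essential surjectivity.}
Let $F_0\in Sh(Y,\La_{b_1})$. Apply (S2) to the family $\psi^\ell\circ\phi_b^r$, with $(b,r,\ell)\in U\times\R^2$. The non-zero covectors in the singular support of the resulting sheaf have the form
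\[\psi^\ell\phi_b^r(x)-\Big(\int_0^r(\partial_bq)(\phi_b^{r'}x)\,dr'\Big)db-q_b(x)\,dr-g(\phi_b^rx)\,d\ell,\qquad x\in\La_{b_1}\setminus0 .\]
Restrict this sheaf to $\{\ell=-Le^{-\kappa r},\ r>0\}$ and call the result $\wt F$. The $dr$-component becomes
\[-q_b(x)-L\kappa e^{-\kappa r}g(\phi_b^rx).\]
By \eqref{e:exp} and \eqref{e:good}, this is negative once the constant $L$ is large. So the slices $\wt F_r$ on $Y\times U$ form a direct system. Put $F=\colim_{j\to\infty}\wt F_j$.

By (S1), and since $\ell\to0$, a point $(x;b,\nu)$ of $SS(F)$ is a limit of points $(x_j;b_j,\nu_j)$ along a sequence $j\to\infty$. Here the trajectory of $x_j$ lies in $\{p_{b_j}\ge0\}$ for times in $[-j,0]$, and $\nu_j$ is the integral \eqref{e:nu} taken over $[-j,0]$. If $x=0$, then $\nu=0$ by \eqref{e:exp}. Otherwise the whole backward trajectory of $x$ lies in $\{p_b\ge0\}$, and \eqref{e:nu} holds by dominated convergence. Hence $SS(F)\subset\La$.

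Since $q_{b_1}$ vanishes on $\La_{b_1}$, the quantization of $\phi_{b_1}^r$ takes $F_0$ to a family that is constant in $r$. So $i^*\wt F_j$ is the image of $F_0$ under the quantization of $\psi^\ell$, for $\ell=-Le^{-\kappa j}$. Now $i^*$ commutes with colimits, and (S3) gives $i^*F\simeq F_0$.

\smallskip
{\bf Step 3: Coverings.}
Let $\varpi$ be a regular covering. The adjoint functors $\varpi_!$ and $\varpi^*$ preserve the singular support conditions and commute with restriction. So restriction is an isomorphism on $\Hom(F,\varpi^*F')=\Hom(\varpi_!F,F')$, and its image contains all pull-backs. Every sheaf $F$ on the covering is a retract of $\varpi^*\varpi_!F$, and the last assertion follows.
\end{proof}

\section{The Skeleton of a Laurent Polynomial}

\subsection{Moment coordinates}
Let $c$ lie in $\widehat B$ or in $(\C^*)^N$, and put $\theta_i=\arg c_i$. Let $X_{\ge0}\subset\R^N_{\ge0}$ consist of $0$ and the points
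\[x_i=e^{\langle m,v_i\rangle}\ \ (v_i\in\Theta),\qquad x_i=0\ \ (v_i\notin\Theta),\]
where $m\in\MM_\R$ and $\Theta$ is a face at infinity. This closed cone is the non-negative part of a union of affine toric varieties.

By the moment map theorem \cite[\S4.2]{Fu}, $x\mapsto\sum|c_i|x_iv_i$ is a homeomorphism $X_{\ge0}\to\sigma$. It takes the stratum of $\Theta$ diffeomorphically to the relative interior of $\cone(\Theta)$. For $u\in\sigma$ with preimage $x$, put
\[\xi^c_i(u)=|c_i|x_i,\qquad Z=\sum_i\xi_i^c(u)e^{\sqrt{-1}\theta_i}v_i=\sum_ic_ix_iv_i .\]
The map $\xi^c$ is homogeneous, continuous in $(c,u)$, and constant on the $\MM_{\C^*}$-orbit $b$ of $c$. Define
\[\gamma(b)=\min\big\{|Z|^2/|\xi^c(u)|:\ c\in b,\ u\in\sigma,\ |u|=1\big\}.\]
The vector $Z$ is the logarithmic gradient of $\sum_{v_i\in\Theta}c_iz^{v_i}$ at $z=e^m$. So the continuous function $\gamma$ is positive exactly when $c$ is nondegenerate.

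We treat $\xi^c$ and $\xi^C$ together, and write $\xi$ for either. In the first case the angles $\theta$ range over those of the orbit $b$, and $\gamma=\gamma(b)$. In the second case $C$ is any chamber, the angles $\theta=2\pi y$ are arbitrary, and $\gamma=1$.

Extend $\xi$ to $\NN_\R$ by $\xi(u)=\xi(\bar u)$, where $\bar u$ is the point of $\sigma$ nearest to $u$. For a map $\zeta:\NN_\R\setminus0\to\R^N$ put
\[D_j=\xi_j\,\partial_{v_j},\qquad Q(\zeta)=\sum_{i,j}D_j\zeta_i\,\cos(\theta_i-\theta_j).\]
If $c_i=0$ we only use maps with $\zeta_i\equiv0$, so the undefined angle $\theta_i$ plays no role.

\begin{lemma}\label{l:xi}
There is $K\ge2$, depending only on the $v_i$, such that $\xi$ is $(K-1)$-Lipschitz. The derivatives $D_j\xi_i$ exist everywhere, and
\[|D_j\xi_i|\le K\xi_i,\qquad Q(\xi)\ge\gamma|\bar u| .\]
\end{lemma}

\begin{proof}
If $\xi_j(u)>0$, then $v_j$ is parallel to the smallest face of $\sigma$ containing $\bar u$. Hence
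\begin{equation}\label{e:proj}
\overline{u+w}=\bar u+w\quad\text{for small }w\in\operatorname{span}(v_j:\xi_j(u)>0).
\end{equation}
For $\xi^C$ this gives $D_j\xi_i=\mathbf 1_{i=j}\,\xi_i$, so $Q(\xi)=|\xi|\ge|\bar u|$.

For $\xi^c$, let $H=\sum\xi_i\,v_iv_i^T$. It is positive definite on the span in \eqref{e:proj}, and $\|H\|\le|\xi|$. Differentiating the parametrization by $m$ gives $\partial_w\xi_i=\xi_i\langle v_i,H^{-1}w\rangle$. Thus
\[Q(\xi)=\langle\overline Z,H^{-1}Z\rangle\ge|Z|^2/|\xi|\ge\gamma|\bar u| .\]

For a basis $(v_i)_{i\in J}$ of $\NN_\R$, let $V_J$ be the restriction of $V$ to $\R^J$. Inside a full-dimensional $\cone(\Theta)$, Cramer's rule and the Cauchy--Binet formula give
\[d\xi^c=\sum_J\frac{\det(V_J)^2\prod_{i\in J}\xi_i}{\det H}\;V_J^{-1},\]
a convex combination of the $V_J^{-1}$. Almost everywhere on $\sigma$, $d\xi^C$ is one of the $V_J^{-1}$. Since $\sigma$ is convex and $u\mapsto\bar u$ is $1$-Lipschitz, we may take $K=1+\max_J\|V_J^{-1}\|$. In both cases $D_j\xi_i=D_i\xi_j$, which gives the remaining bound.
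\end{proof}

\begin{lemma}\label{l:smooth}
For every $\delta>0$ there is a smooth homogeneous map $\zeta:\NN_\R\setminus0\to\R^N_{\ge0}$ with $\|d\zeta\|\le K$, such that $\zeta_i$ vanishes near $\{\xi_i=0\}$ and
\[|\zeta-\xi|<\delta,\qquad Q(\zeta)>\gamma|\bar u|-\delta\qquad\text{on }|u|=1 .\]
For $\xi=\xi^C$ we can also arrange that
\begin{equation}\label{e:diag}
|D_j\zeta_i-\mathbf 1_{i=j}\,\zeta_i|\le\delta\,\xi_i .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth $g:[0,\infty)\to[0,1]$ that vanishes near $0$, equals $1$ on $[\delta_1,\infty)$, and satisfies $|xg'(x)|\le\delta_1$. This is possible because $\int_0dx/x$ diverges. Put $\zeta_i^0=\xi_i\,g(x)$ with $x=\xi_i/|u|$. Almost everywhere,
\[d\zeta_i^0=g(x)\,d\xi_i+xg'(x)\,(d\xi_i-x\,d|u|).\]
By Lemma \ref{l:xi}, $\|d\zeta^0\|\le K-1+O(\delta_1)$ and
\[D_j\zeta_i^0=g(x)D_j\xi_i+O(\delta_1)\xi_i=D_j\xi_i+O(\delta_1)|u| .\]
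So for small $\delta_1$, all the required inequalities hold almost everywhere for $\zeta^0$, with $\delta/2$ in place of $\delta$.

Now let $\zeta(u)$ be the average of $\zeta^0(u+\delta_2|u|w)$ against a smooth probability density in $w$ supported in the unit ball. It is smooth and homogeneous. The vector fields $D_j$ are Lipschitz and $d\zeta^0$ is bounded. Hence on the unit sphere $d\zeta$ and $D_j\zeta$ differ from the averages of $d\zeta^0$ and $D_j\zeta^0$ by $O(\delta_2)$, and the inequalities persist up to $O(\delta_2)$. On the support of $\zeta_i$, the ratio $\xi_i/|u|$ has a positive lower bound that is uniform for small $\delta_2$. So the error can be absorbed in \eqref{e:diag} as well.
\end{proof}

\subsection{The Hamiltonians}
Let $0<\epsilon\le1/(2K)$. A smooth homogeneous map $\zeta:\NN_\R\setminus0\to\R^N_{\ge0}$ is {\bf $\epsilon$-adapted} to $b$, or to $C$, if $\|d\zeta\|\le K$, if $\zeta_i\equiv0$ whenever $\xi_i\equiv0$, and if
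\[|\zeta-\xi|<\frac{\epsilon^2}{4K},\qquad Q(\zeta)>2K\epsilon|\bar u|-\frac{\epsilon^2}{4K}\qquad\text{on }|u|=1 .\]
This condition is convex in $\zeta$ and open in $(b,\epsilon)$. By Lemma \ref{l:smooth}, adapted maps exist if $2K\epsilon\le\gamma$. Put
\begin{equation}\label{e:pq}
p=\sum_i\zeta_i(u)\cos\theta_i-\epsilon|u|,\qquad q=\frac1{2\pi}\sum_i\zeta_i(u)\sin\theta_i .
\end{equation}
Since the fiber covector is $-u$, the fiberwise flow of $q$ is
\begin{equation}\label{e:flow}
\dot u=\sum_j\zeta_j\cos\theta_j\,v_j,\qquad \dot\theta_i=-\sum_j\partial_{v_i}\zeta_j\,\sin\theta_j .
\end{equation}

\begin{lemma}\label{l:expand}
If $\zeta$ is $\epsilon$-adapted, then $\dot p\ge\epsilon^2|u|/4$ on $\{p\ge0\}$.
\end{lemma}

\begin{proof}
Let $|u|=1$ and $\delta=\epsilon^2/4K$. By \eqref{e:flow},
\[\dot p=\sum_{i,j}\zeta_j\,\partial_{v_j}\zeta_i\cos(\theta_i-\theta_j)-\epsilon\frac{d|u|}{dr}\ \ge\ Q(\zeta)-K\delta-\epsilon|\zeta| .\]
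We have $K|\bar u|\ge|\xi|\ge|\zeta|-\delta$, and $p\ge0$ forces $|\zeta|\ge\epsilon$. So $\dot p\ge\epsilon|\zeta|-3K\delta\ge\epsilon^2/4$.
\end{proof}

\subsection{The core in a chamber}

\begin{proposition}\label{p:fltz}
Let $C$ be any chamber and fix $\epsilon$. Let $\zeta^C$ be given by Lemma \ref{l:smooth} for $\xi^C$, with $\delta$ small enough. Then \eqref{e:pq} is an expanding pair on $\T^N\to\LL_\T$, and its core is exactly $\La_C$.
\end{proposition}

\begin{proof}
For small $\delta$, the map $\zeta=\zeta^C$ is $\epsilon$-adapted to $C$, so the pair is expanding. By Lemma \ref{l:expand}, the constant $A_0$ in the proof of Lemma \ref{l:core} is independent of $\delta$. So is $\kappa$, and we may assume $N\delta<\kappa$.

Only vectors $v_j$ with $\xi_j>0$ occur in $\dot u$. By \eqref{e:proj} and the Lipschitz property, along every trajectory $u-\bar u$ is constant and
\begin{equation}\label{e:xidot}
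\dot\xi_i=\zeta_i\cos\theta_i .
\end{equation}
Put $q_i=\xi_i\sin\theta_i$. By \eqref{e:flow} and \eqref{e:diag},
\[\dot q_i=-\cos\theta_i\sum_j\big(D_i\zeta_j-\mathbf 1_{i=j}\,\zeta_j\big)\sin\theta_j,\qquad\text{so}\qquad|\dot q_i|\le\delta\sum_j|q_j| .\]

Consider a trajectory in the core. For $r\le0$,
\[\sum_i|q_i(0)|\le e^{N\delta|r|}\sum_i|q_i(r)|=O\big(e^{(N\delta-\kappa)|r|}\big).\]
Hence all $q_i$ vanish on the core. Since $d\zeta_j=0$ wherever $\xi_j=0$, the angles $\theta$ are constant along the trajectory. If $\xi_i(0)>0$, then $\cos\theta_i=\pm1$. The sign is $+$ by \eqref{e:xidot}, because $\xi_i\to0$ as $r\to-\infty$. Also $u-\bar u$ is constant and tends to $0$. So $u\in\sigma$, and $y_i\in\Z$ for all $i\in\supp\xi(u)$.

Conversely, take such a point $(y,u)$ with $u\ne0$, and let $I=\supp\xi(u)$. Its trajectory keeps $y$ fixed and solves $\dot\xi_i=\zeta_i$ for $i\in I$. As $\zeta_i=O(\xi_i)$, it stays in the relative interior of $\cone(v_i:i\in I)$. There $p\ge(1-\delta-\epsilon)|u|>0$, so the point lies in the fiberwise core.

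Finally, the coefficient of $-dy_i$ in the full covector has derivative $\partial q/\partial y_i=\zeta_i\cos\theta_i$. By \eqref{e:xidot} and decay at $-\infty$, it equals $\xi_i(u)$ on the core. The resulting set of covectors is $\La_C$.
\end{proof}

\section{Proof of Theorem \ref{t:wall}}

\subsection{The two ends}
A piece belonging to $\La_W$ but not to $\La_{C_-}$ has $I\supset[N]_-$ and $a\cdot d\ge\alpha$, by (W3). A piece belonging to $\La_{C_-}$ but not to $\La_W$ has $I\supset[N]_+$ and $a\cdot d\ge\alpha+\eta_+$. Both lie over $\{\lambda\ge\alpha\}$. Likewise the pieces in which $\La_W$ and $\La_{C_+}$ differ lie over $\{\lambda\le\alpha+\eta_+-1\}$. This proves (1).

By Theorem \ref{t:inv} and Proposition \ref{p:fltz}, restriction from either open half-space in (1) to any fiber in it is an equivalence. The function $j(t)$ is constant on each half-space. So (2) holds on a half-space once it holds at one of its points, and we may assume
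\[\alpha-1<h<\alpha+\eta_+,\qquad h=\lambda(t).\]
Then $W'=W_{j(t)}$ has $\max W'=\min(\max W,\ \lceil h\rceil+\eta_--1)$.

The skeletons $\La_{W'}\subset\La_W$ agree over $t$. Indeed, a piece in which they differ has $I\supset[N]_+$ and $a\cdot d\ge\lceil h\rceil+\eta_-$. At a point of it over $t$ we must have $h=a\cdot d-\eta_-$ and $y_i=d_i+1$ for all $i\in[N]_-$. That covector also lies in $\La(d+e_{[N]_-},I\cup[N]_-)$. This piece belongs to $\La_{W'}$, by (W2) and because $h\in W'$.

It remains to prove that the restriction $\rho:Sh(\cY,\La_{W'})\to Sh(\cY_t,\La_{W'}|_{\cY_t})$ is an equivalence. It suffices to do so on the covers $\R^N$ and $\mu^{-1}(t)$, and then take $\MM$-equivariant objects.

\subsection{Reduction to one cone}
For $\tau\in\overline\Sigma$, let $\La^\tau$ be the union of the pieces of $\La_{W'}$ with $I\subset I_\tau$. It contains every covector of $\La_{W'}$ supported in $I_\tau$. By (W2) it is pulled back from $\R^{I_\tau}$.

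\begin{lemma}
If $SS(F)\subset\La_{W'}$, then $SS(F*\mathbf e_\tau)\subset\La^\tau$. The same holds on $\mu^{-1}(t)$ for the restricted skeletons.
\end{lemma}

\begin{proof}
Take a covector of $SS(F*\mathbf e_\tau)$, with fiber part $-u$, and sequences as in (S4). Then $u$ lies in the relative interior of a face $\tau'$ of $\tau$. Passing to a subsequence, we may assume that the covectors at $y_j$ come from pieces with the same $I$. The limit covector then comes from some $\xi\ge0$ supported in $I$, with $V\xi=u$, and $(y_j,-\xi)\in\La_{W'}$ for all $j$. By (W1), $(y_j,-\xi)\in\La^{\tau'}$.

The point $m_j\in\tau^\vee$ annihilates a vector of $\tau$ tending to $u$. So it annihilates $\tau'$ for large $j$. Thus translation by $m_j$ preserves the closed set $\La^{\tau'}\subset\La^\tau$, and the lemma follows.
\end{proof}

The sheaf $\C_\sigma$ is the finite limit of the $\C_\tau$ over $\tau\in\overline\Sigma$. By (S4), in both the source and the target of $\rho$ we therefore have
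\[F\simeq\lim_\tau F*\mathbf e_\tau,\qquad \Hom(F,F')\simeq\lim_\tau\Hom(F*\mathbf e_\tau,F'*\mathbf e_\tau).\]
Convolution commutes with $\rho$ by base change. So it suffices to show that $\rho$ is an equivalence for each $\La^\tau$.

\subsection{One cone}
The sheaves in question are pulled back from $\R^{I_\tau}$ and from the image of $\mu^{-1}(t)$ in it. If $I_\tau$ contains neither $[N]_+$ nor $[N]_-$, this image is all of $\R^{I_\tau}$ and there is nothing to prove. Otherwise it is the hyperplane $Y_h=\{a\cdot y=h\}$. From now on we work in $\R^{I_\tau}$.

Call $d\in\Z^{I_\tau}$ {\bf visible} if its cube $d+(0,1]^{I_\tau}$ meets $Y_h$. This means $h-\eta_+<a\cdot d<h+\eta_-$, and it holds whenever $a\cdot d\in W'$. Let $O_d=d+\R_{>0}^{I_\tau}$. If $a\cdot d\in W'$, then $SS(\C_{O_d})\subset\La^\tau$, and $\C_{O_d}$ corepresents the stalk on the cube of $d$.

The corresponding statement holds on $Y_h$. Let $F$ have singular support in $\La^\tau|_{Y_h}$, and let $y\in Y_h$ lie in the cube of $d$. We claim that
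\begin{equation}\label{e:probe}
\Gamma(O_d\cap Y_h,F)\simeq F_y .
\end{equation}
An integer coordinate of a point $x\in O_d$ satisfies $x_i\ge d_i+1\ge y_i$. So every covector of the skeleton at $x$ is $\le0$ on $x-y$. Choose a smooth strictly convex exhaustion function $\varphi$ of $O_d\cap Y_h$ with minimum at $y$. For $x\ne y$ we have $d\varphi_x(x-y)>0$, so $d\varphi_x\notin SS(F)$. The microlocal Morse lemma gives \eqref{e:probe}. In particular, the stalk depends only on $d$. Call it $F_d$.

Next we show that if $F_d=0$ whenever $a\cdot d\in W'$, then $F=0$. Let $d$ be visible with $a\cdot d<\alpha$. Then $a\cdot d<h<a\cdot d+\eta_+$. So $Y_h$ meets transversally the interior of the face underlying $\La(d,[N]_-)$. This piece is absent from $\La^\tau$, so the cube $(F_{d-e_J})_{J\subset[N]_-}$ is acyclic. Its terms other than $F_d$ have weights in $(a\cdot d,\max W']$. Descending induction gives $F_d=0$.

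If $d$ is visible with $a\cdot d>\max W'$, then $W'=W$ and $a\cdot d-\eta_-<h<a\cdot d$. The same argument, with $\La(d,[N]_+)$ and ascending induction, gives $F_d=0$. Both inductions also work on $\R^{I_\tau}$, where visibility is not needed.

Thus the $\C_{O_d}$ with $a\cdot d\in W'$, and their restrictions, are compact generators of the two categories. The functor $\rho$ preserves colimits, and it is fully-faithful on these generators by \eqref{e:probe}. This proves (2).

\subsection{The jumps}
By \S\ref{s:ccc}, $\cA_j$ consists of the modules $F$ pushed forward from $\cX_\omega$ such that $\Kos_{[N]_+}(F)$ has weights $\le\max W_j$ and $\Kos_{[N]_-}(F)$ has weights $\ge\alpha$. For $\lambda(\chi)\in W_j$, the direct image of $\cP_\chi|_{\cX_\omega}$ lies in $\cA_j$, since the terms of its \v Cech complex come from the sheaves $\C_{O_d}$ for the various $\tau$. These objects corepresent stalks. By the two inductions above they are compact generators of $\cA_j$.

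Let $w=\max W_j$. By the descending induction, the right orthogonal of $\cA_{j-1}$ consists of the $F\in\cA_j$ that vanish in weights $<w$. Write $S=S_0\otimes S_+\otimes S_-$ according to the sign of $a_i$. Let $F^0$ be a graded $S_0$-module concentrated in weight $w$. The Koszul resolution in the variables of $S_-$ shows that, for such $F$,
\[\Hom_S(F^0\otimes S_+,F)=\Hom_{S_0}(F^0,F^w),\]
where $F^w$ is the part of weight $w$. The map $F^w\otimes S_+\to F$ is an isomorphism, by the ascending induction applied to its cone.

Moreover, $F^0\otimes S_+$ lies in $\cA_j$ if and only if $\Kos_I(F^0)=0$ for every set $I$ of weight-zero indices with $I\cup[N]_+\cup[N]_-\notin\Sigma_\omega$. This says that $F^0$, after a shift of grading, is pushed forward from $\cZ$. So the orthogonal is $\QCoh(\cZ)$.

For $\lambda(\chi)=w$, the same Koszul resolution decomposes $\cP_\chi$ into compact objects of the two factors. This proves (3).\qed

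\section{Proof of Theorem \ref{t:main}}

\subsection{The global skeleton}
Let $C$ be a nef chamber and $\emptyset\ne I\in\Sigma_C$. The character $\sum\beta_i$ has a non-negative lift to $\R^N$ vanishing on $I$. So there is $m\in\MM_\R$ with $\langle m,v_i\rangle\le1$ for all $i$, and equality for $i\in I$. Thus the $v_i$ with $i\in I$ lie on a face at infinity. It follows that if $u$ is in the relative interior of $\cone(\Theta)$, then $\xi^C(u)$ is supported on $\Theta$.

Let $c\in(\C^*)^N$. By Lagrange multipliers, $\xi^c(u)$ minimizes the convex function $\sum\xi_i(\log\xi_i+\tilde s_i)$ among all $\xi\ge0$ supported on $\Theta$ with $V\xi=u$. The term $\sum\xi_i\log\xi_i$ is bounded for $|u|=1$. So there is $K_1$, independent of $c$, with
\begin{equation}\label{e:trop}
\tilde s\cdot\xi^c(u)\le\tilde s\cdot\xi^C(u)+K_1\qquad(u\in\sigma,\ |u|=1).
\end{equation}
This inequality does not depend on the lift $\tilde s$ of $s$.

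Choose a maximal $I\in\Sigma_C$ containing $\supp\xi^C(u)$, and the lift that vanishes on $I$. Then \eqref{e:trop} reads $\sum_{j\notin I}\tilde s_j\xi^c_j(u)\le K_1$. For $s\in C$, these $\tilde s_j$ tend to infinity with the distance from $s$ to $\partial C$. Hence $\xi^c\to\xi^C$ uniformly on the unit sphere as this distance grows.

The $v_i$ with $i\in I$ are independent. So $|Z|^2/|\xi|$, computed with $\xi^C$ and arbitrary angles, has a positive lower bound $\gamma_0$, which we take common to all nef $C$. Fix $\epsilon_0$ with $2K\epsilon_0<\min(1,\gamma_0)$, and take $\zeta^C$ as in Proposition \ref{p:fltz}.

For small $\delta_0$, the open sets
\[O_C=\Big\{b\in B:\ \max_{|u|=1}|\xi^c-\xi^C|<\delta_0\Big\}\]
are disjoint. On $O_C$ we have $\gamma>2K\epsilon_0$, and $\zeta^C$ is $\epsilon_0$-adapted to every point. Choose $s_C$ so deep in $C$ that $|\xi^c-\xi^C|<\delta_0/2$ over $B_C$. Then $\gamma>0$ there, so $B_C\subset B$, and the closure of $B_C$ in $B$ lies in $O_C$.

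Choose a smooth function $\epsilon:B\to(0,\epsilon_0]$ with $2K\epsilon<\gamma$ that equals $\epsilon_0$ near each $\overline{B_C}$. Adapted maps exist at each point, and being adapted is an open and convex condition. A partition of unity therefore gives a smooth family $\zeta_b$, with $\zeta_b$ being $\epsilon(b)$-adapted to $b$ and equal to $\zeta^C$ on $B_C$. Its $i$-th component vanishes for $b$ near $\{c_i=0\}$. So \eqref{e:pq} defines smooth functions on $E\times(\NN_\R\setminus0)$.

By Lemma \ref{l:expand} they form an expanding pair. Let $\La$ be its core. Theorem \ref{t:inv}, applied in orbifold charts, gives (1). Proposition \ref{p:fltz} and \S\ref{s:ccc} give (2), since the pull-back of $E$ to $\wt B_C$ is $(s_C+C)\times\cY$, and deck transformations shift the grading.

\subsection{Transport across a wall}
We keep the notation of (3).

\smallskip
{\bf Step 1: The path is nondegenerate.}
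Let $O_1\subset\LL_\R$ be a bounded convex open set containing $s_\pm$. Let $J$ be an open interval containing $h$ whose closure misses $\frac12\eta_++\Z$. We claim that for $R\gg0$,
\[O=(O_1+Rs_\omega)\times\lambda^{-1}(J)\subset\wt B .\]

If not, take a sequence of points with $R\to\infty$, together with unit vectors $u\in\sigma$ at which $Z=0$. Pass to a subsequence along which $u$, $\xi^c(u)$ and $y\in\T^N$ converge. In the limit we get $u\ne0$ and $\xi\ge0$ with
\[V\xi=u,\qquad \sum_i\xi_ie^{2\pi\sqrt{-1}y_i}v_i=0,\qquad a\cdot y\in\overline J+\Z .\]
Since $s_\omega\in\overline{C_+}$, it has a lift $\tilde s_\omega\ge0$ that vanishes on $\supp\xi^{C_+}(u)$. Dividing \eqref{e:trop} by $R$ gives $\tilde s_\omega\cdot\xi\le0$. So $\tilde s_\omega$ vanishes on $\supp\xi$, which means that $\supp\xi\in\Sigma_\omega$.

By (W2), the vector $(\xi_ie^{2\pi\sqrt{-1}y_i})_i$ is a non-zero complex multiple of $a$. So modulo $\Z$, the coordinate $y_i$ equals a constant $y_0$ on $[N]_+$ and equals $y_0+\frac12$ on $[N]_-$. As $\sum a_i=0$, this gives $a\cdot y\in\frac12\eta_++\Z$, a contradiction.

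The sets $O$, $\wt B_{C_\pm}$ and $O\cap\wt B_{C_\pm}$ are convex and non-empty. So the transport is the composite equivalence
\[\Psi:\ Sh(\cY,\La_{C_+})\simeq\cC(O)\simeq Sh(\cY,\La_{C_-}).\]

\smallskip
{\bf Step 2: Window line bundles.}
Over a point where all $\cos\theta_i$ are negative we have $p<0$, so $\La$ is the zero section there. This is the lopsidedness mechanism that relates coamoebas to zonotopes \cite{NP,FJ}. In $\R^N$ these points form the boxes $d+(\frac14,\frac34)^N$. Since $\sum a_i=0$, such a box meets $\{a\cdot y=h\}$ if and only if $|a\cdot d-h|<\eta_+/2$, that is, $a\cdot d\in W$.

For each $\chi=\mu(d)$ of weight in $W$, choose a point $y_\chi\in\cY$ in the image of this intersection. Every object of $\cC(O)$ is constant along $(O_1+Rs_\omega)\times\{y_\chi\}$. This gives a natural isomorphism $F_\chi\simeq(\Psi F)_\chi$. By the Yoneda lemma,
\begin{equation}\label{e:line}
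\Psi(\cP_\chi|_{\cX_{C_+}})\simeq\cP_\chi|_{\cX_{C_-}}\qquad(\lambda(\chi)\in W).
\end{equation}

A local system $F$ on $\cY$ extends over $O$ by pull-back. So $\Psi F=F$, and the isomorphisms of stalks are the identity for such $F$. Let $f\in S_{\chi-\chi'}$, viewed as a map $\cP_\chi\to\cP_{\chi'}$, where both weights lie in $W$. Under \eqref{e:line}, $\Psi(f)$ and $f$ induce the same map on $\Hom(-,F)$ for every local system $F$. They therefore agree on the open torus of $\cX_{C_-}$. Being maps of line bundles, they are equal.

\smallskip
{\bf Step 3: Identification of the functor.}
Let $\cB_W\subset\QCoh([\C^N/G])$ be generated under colimits and shifts by the $\cP_\chi$ of weight in $W$. Let $r_\pm:\cB_W\to\QCoh(\cX_{C_\pm})$ be the restrictions. The morphism complexes between the generators lie in degree zero, and line bundles have no negative Ext groups. So a dg functor that takes the generators to line bundles is determined on them by its effect on $H^0$. By Step 2, $\Psi r_+$ and $r_-$ are isomorphic on the generators. Both preserve colimits, so
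\[\Psi\circ r_+\simeq r_-\simeq\Phi_W\circ r_+ .\]

It remains to see that $r_+$ is a localization. Let $U_+\subset\C^N$ be the set where some $x_i$ with $i\in[N]_+$ is non-zero. The local cohomology of $S$ along the complement of $U_+$ has weights $\le-\eta_+$. So $\cB_W\to\QCoh([U_+/G])$ is fully-faithful. The Koszul complex of these $x_i$ is exact on $U_+$, so the image contains every $\cP_\chi$, and the functor is an equivalence.

Thus $r_+$ is identified with restriction from $[U_+/G]$ to its open substack $\cX_{C_+}$, which is a localization. Precomposition with a localization is fully-faithful, so $\Psi\simeq\Phi_W$.\qed

\subsection{Complete intersections}

\begin{proof}[Proof of Corollary \ref{c:ci}]
Let $\C^*$ scale the fibers of $\cX_C\to\cX'$. The section defines a non-zero function $w$ on $\cX_C$ of weight one. Put $\cX_0=[w^{-1}(0)/\C^*]$. By Isik's theorem \cite{Is}, in the equivariant form of \cite{Hi},
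\[\Coh(Y)\simeq\Coh(\cX_0)/\Perf(\cX_0),\]
compatibly with twists by characters of $G$.

The sum of the last $l$ coordinates is a map $\T^N\to\T$, which defines a $\Z$-covering of $\pi^{-1}B^\circ$. By Theorem \ref{t:inv}, sheaves on this covering with singular support over $\La$ form a local system $\cC'$ on $B^\circ$. Through deck transformations it is linear over graded vector spaces. By \S\ref{s:ccc}, applied to $G\times\C^*$, its stalk in $B_C$ is $\QCoh([\cX_C/\C^*])$, and the loops in $B_C$ act by characters of $G$.

The center of this stalk, relative to graded vector spaces, is the graded $E_2$-algebra $HH^*(\cX_C)$. It has no negative cohomology. Its $H^0$ is $\Gamma(\cX_C,\cO)$, because $\cX_C$ has trivial generic stabilizer. Restriction to the subcategory of local systems embeds this ring in $\C[\MM]$, where $m\in\MM$ acts by holonomy along the corresponding loop in the fiber.

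Transport preserves local systems, and it preserves these holonomies because $E$ is a principal bundle. So $w$ is invariant under monodromy. A category is canonically linear over the connective cover of its center, which here is the ring $H^0$. Hence $\cC'$ is a local system of categories linear over the graded ring $\C[w]$.

Base change along $\C[w]\to\C$ gives a local system with stalk $\QCoh(\cX_0)$. Its compact objects form $\Perf(\cX_0)$. Since $\cX_C$ is smooth, the objects whose direct image in $\cC'$ is compact form $\Coh(\cX_0)$. Monodromy preserves both subcategories, so it acts on their quotient.
\end{proof}

\end{document}
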